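# Compact projective special Kähler manifolds that are not locally symmetric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct compact projective special Kähler manifolds of complex dimensions 2, 3 and 4 that are not locally homogeneous. Their monodromy is Zariski dense in the symplectic group. The four-dimensional example is a branched cover of the moduli space of marked cubic surfaces. We also prove a Cartan–Hadamard theorem for all complete projective special Kähler manifolds: the universal cover is Stein and diffeomorphic to Euclidean space, the period map is an embedding, and the monodromy is discrete and faithful.

## 1. Introduction

Projective special Kähler (PSK) geometry is the geometry of the Weil–Petersson metric on moduli of Calabi–Yau threefolds, and it is the input of the c-map. Mantegazza [Ma] characterised it intrinsically by two equations for a Kähler metric and a cubic tensor, the deviance. He solved them on Lie groups of real dimension four and found only symmetric spaces.

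Many complete examples are known. They include symmetric spaces [AC], homogeneous spaces [dWVP], images of the r-map [CHM], and domains with regular boundary behaviour [CDS]. Compact examples are much harder to find. On a Riemann surface the equations are a case of Hitchin's equations and have many solutions. In complex dimension at least two they are overdetermined, and to my knowledge every compact example known so far is locally symmetric. There are also rigidity results. Friedman and Laza [FL] show that a semi-algebraic horizontal subvariety of a period domain, invariant under a sufficiently large discrete group, is Hermitian symmetric; see also [Ce].

**Theorem A.** *For each n = 2, 3, 4 there is a smooth projective n-fold M with a projective special Kähler metric of non-constant scalar curvature. Its monodromy is Zariski dense in Sp(2n+2,ℝ). The manifold M is a cover, branched to order five, of*

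* *n = 2: the square of an arbitrary elliptic curve, blown up at a point;*
* *n = 3: ℙ³, blown up along the six-fold points and triple lines of the D₄ arrangement;*
* *n = 4: Naruki's compactification of the moduli space of marked cubic surfaces.*

*For n = 2 this gives uncountably many pairwise non-biholomorphic examples on one closed smooth 4-manifold.*

The second result holds in every dimension, with no assumption on the sign of the curvature. The terms are recalled in §2.

**Theorem B.** *Let M be a complete connected PSK manifold of complex dimension n ≥ 1, with universal cover M̃ and monodromy ρ: π₁(M) → Sp(V), where V = ℝ²ⁿ⁺².*

1. *M̃ is Stein and diffeomorphic to ℝ²ⁿ.*
2. *The period map is a closed embedding of M̃ into the set of positive lines in ℙ(V_ℂ). The flat coordinates map the conic special Kähler manifold over M̃ diffeomorphically onto an open cone 𝒟 ⊂ V.*
3. *The representation ρ is faithful. Its image is discrete and is not a lattice. For p ∈ M̃ there are a, b > 0 such that log‖ρ(g)‖ ≥ a·d(p,gp) − b for all g ∈ π₁(M).*

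Thus the manifolds of Theorem A are aspherical. Their fundamental groups are Kähler groups that embed as discrete Zariski dense subgroups of infinite covolume in Sp(6,ℝ), Sp(8,ℝ) and Sp(10,ℝ). They act properly and cocompactly on open subsets of ℝℙ⁵, ℝℙ⁷ and ℝℙ⁹. I make no claim that the monodromy is integral, and existence for n ≥ 5 remains open.

Theorem A rests on a numerical criterion. Call a cubic form C *nondegenerate* if C(v,·,·) = 0 implies v = 0.

**Theorem C.** *Let M be a connected smooth projective n-fold, n ≥ 2, with ample canonical class K. Let L be a line bundle with class ℓ, and let C ∈ H⁰(M, S³T\*⊗L⁻²) be nondegenerate at some point. Suppose that*

$$(n-1)\,\ell K^{n-1}\le K^n<(n+1)\,\ell K^{n-1},\tag{1}$$

$$\big((n+1)\ell^2-2\ell K+c_1^2-2c_2\big)K^{n-2}=0.\tag{2}$$

*Then M has a PSK structure with Hodge line bundle L and cubic form C. If C vanishes at some point, then the scalar curvature is non-constant and the monodromy is Zariski dense.*

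**Sources of the methods.** Theorem C follows Simpson's approach to uniformisation [S1]. Covers of exponent five go back to Hirzebruch's construction of ball quotients [Hi]; see also [DM]. The cubic form for n = 4 comes from the observation that Coble's embedding of the moduli space of marked cubic surfaces in ℙ⁹ is Legendrian, which I have not found in the literature. Theorem B uses the fact that critical points of the central charge are local minima [FGK], together with Lu's bound on the cubic form [Lu]. Filip [Fi] used related gradient arguments for a different class of rank four variations over curves.

## 2. Conventions

We use the standard Hodge-theoretic description of PSK manifolds [St, Fr, ACD]. Let (V,Q) be a real symplectic space of dimension 2n+2, and put ⟨a,b⟩ = iQ(a, b̄) on V_ℂ. A PSK structure on M consists of a representation ρ: π₁(M) → Sp(V) and an equivariant holomorphic immersion M̃ → ℙ(V_ℂ), the *period map*, with two properties.

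* It is Legendrian: Q(σ,dσ) = 0 for local lifts σ.
* The form ⟨ , ⟩ is positive on the line L = ℂσ, and has signature (1,n) on the span of σ and its first derivatives.

The conic special Kähler manifold of [Ma] is L∖0. Its flat connection is pulled back by the local diffeomorphism σ ↦ Re σ ∈ V.

The flat bundle with fibre V_ℂ has an orthogonal decomposition

$$E=E_0\oplus E_1\oplus E_2\oplus E_3=L\oplus(L\otimes T)\oplus(L^{-1}\otimes T^*)\oplus L^{-1}.\tag{3}$$

The form ⟨ , ⟩ has sign (−1)ʲ on E_j, and conjugation exchanges E_j and E_{3−j}. The flat connection is ∇+θ+θ†, where ∇ is the Chern connection of (3). For a local generator e of L,

$$\theta_v e=e\otimes v,\qquad \theta_v(e\otimes w)=e\,C(v,w,\cdot),\qquad \theta_v(e^{-1}\otimes\alpha)=\alpha(v)e^{-1}.\tag{4}$$

Here C ∈ H⁰(S³T\*⊗L⁻²) is the cubic form. Up to normalisation it is the deviance of [Ma].

Normalise the Kähler metric g so that E₁ = L⊗T isometrically. Then L has curvature g, and in a unitary frame

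$$R_{i\bar jk\bar l}=-\delta_{ij}\delta_{kl}-\delta_{il}\delta_{kj}+\sum_p C_{ikp}\overline{C_{jlp}}.\tag{5}$$

In particular, the scalar curvature is a constant multiple of |C|² − n(n+1).

## 3. Proof of Theorem C

Define a holomorphic bundle E and a field θ by (3) and (4). Symmetry of C gives θ∧θ = 0. We have c₁(E) = 0 and

$$\operatorname{ch}_2(E)=2\operatorname{ch}_2(L\oplus L\otimes T)=(n+1)\ell^2-2\ell K+c_1^2-2c_2.$$

### Stability

Take degrees with respect to K, and put η = ((n+1)ℓ−K)Kⁿ⁻¹. Condition (1) says that 0 < η ≤ 2 deg L. By the Aubin–Yau theorem M is Kähler–Einstein, so L⊗T is semistable. Its slope is μ = (η − deg L)/n.

Let G ⊂ E be a θ-invariant subsheaf with 0 < rk G < rk E. Pass to the associated graded sheaf for the filtration ⊕_{i≥j}E_i, and saturate. This preserves rank and invariance and does not decrease the degree. So we may assume G = ⊕G_j with each G_j ⊂ E_j saturated.

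Nondegeneracy of C has two consequences. If G₀ ≠ 0 then G = E, so G₀ = 0. Also G₁ ≠ 0 implies G₂ ≠ 0, which implies G₃ ≠ 0. Hence G₃ = E₃.

Let G₁′ ⊂ L⊗T be the annihilator of G₂. Then

$$\deg G=-\deg L+\deg G_1+\deg G_1'-\deg(L\otimes T)\le-\eta+r\mu,$$

where r = rk G₁ + rk G₁′. We have r < 2n, because G₁ = E₁ and G₂ = 0 cannot both hold. If μ ≤ 0, then deg G ≤ −η < 0. If μ > 0, then deg G < −η + 2nμ = η − 2 deg L ≤ 0. So (E,θ) is stable.

### The real structure

Simpson's theorem [S1, Theorem 1 and Proposition 3.4] states that a stable Higgs bundle with c₁ = 0 and ch₂·Kⁿ⁻² = 0 has a Hermitian metric k for which ∇+θ+θ† is flat. This metric is unique up to a constant factor, and the monodromy is irreducible [S2, §1].

For |t| = 1, the automorphism acting by tʲ on E_j carries θ to tθ, which does not change the equation for k. By uniqueness, the E_j are orthogonal. It follows that ⟨ , ⟩ = ⊕(−1)ʲk|E_j is parallel for the flat connection.

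Define a symplectic form on E by Q(e,e⁻¹) = 1 and Q(e⊗w, e⁻¹⊗α) = −α(w), with Q(E_i,E_j) = 0 for i+j ≠ 3. Each θ_v is Q-skew, so Q is an isomorphism of Higgs bundles E → E\*. By uniqueness we can scale k so that this is an isometry. Then Q is parallel too.

Define a parallel antilinear map τ by ⟨a,b⟩ = iQ(a,τb). Take a unitary basis a_j adapted to E₀⊕E₁, and its Q-dual basis b_j of E₃⊕E₂, which is also unitary. With ε_j = ⟨a_j,a_j⟩ = −⟨b_j,b_j⟩, we find

$$\tau a_j=-i\varepsilon_jb_j,\qquad \tau b_j=-i\varepsilon_ja_j.$$

Hence τ² = 1 and Q is real. The monodromy therefore lies in Sp(2n+2,ℝ).

The line E₀ is holomorphic for the flat connection, and its derivative is the isomorphism θ: L⊗T → E₁. Since E₀⊕E₁ is Lagrangian of signature (1,n), we have a PSK structure.

### Zariski density

Suppose that C has a zero. Then |C| is non-constant, so the scalar curvature is non-constant and ∇C ≢ 0.

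Let 𝐆 ⊂ Sp(V_ℂ) be the Zariski closure of the monodromy, with Lie algebra 𝔤. The hypotheses of the theorem persist on finite étale covers. Hence 𝐆⁰ acts irreducibly, and 𝐆 is reductive.

A reductive group is the stabiliser of its invariant tensors. On a compact Kähler manifold, flat tensors are killed by θ and θ† [S2, §1]. So θ and θ† take values in the flat subbundle 𝔤 ⊂ End E, which is therefore ∇-invariant.

Thus x = (∇_wθ)_v belongs to 𝔤. Its only component is the map E₁ → E₂ given by the symmetric form (∇_wC)(v,·,·). Choose a point and vectors v, w, y with x(y,y) ≠ 0. Then

$$[\theta_y,[\theta_y,x]]=-2\,\theta_y\,x\,\theta_y\colon E_0\to E_3$$

is an element of 𝔤 of rank one.

Identify 𝔰𝔭(V_ℂ) with S²V_ℂ. The closed cone S = {u : u² ∈ 𝔤} is nonzero. If u, u′ ∈ S and Q(u,u′) ≠ 0, then [u²,u′²] is a nonzero multiple of uu′, so u+u′ ∈ S.

An irreducible component S₀ of S is 𝐆⁰-invariant, so it spans V_ℂ. A general pair of its points is therefore not Q-orthogonal. The closure of S₀+S₀ is then an irreducible subset of S containing S₀, so it equals S₀. Hence S₀ is linear, S₀ = V_ℂ, and 𝔤 = 𝔰𝔭(V_ℂ). ∎

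## 4. Quintic covers

Let X be a smooth projective variety and B = ΣB_i a simple normal crossing divisor. A *quintic cover* of (X,B) is a finite map f: M → X, with M smooth and connected, locally given by s_i = w_i⁵ on the coordinates defining B and by the identity on the others. Write f\*B_i = 5B_i′.

A quintic cover exists under the following condition.

**(U)** For each point x and each B_i through x, some unit on X∖B has order one along B_i and order zero along the other components through x.

Indeed, normalise X in the field generated by the fifth roots of all units. The units form a finitely generated group modulo constants. Near x each unit is a monomial in the s_i times an invertible function. By (U), the local extension is therefore exactly the one generated by the fifth roots of the s_i.

### Chern classes

Write p₁ = c₁² − 2c₂. The equality Ω¹_M(log B′) = f\*Ω¹_X(log B) and the residue sequences show that K_M and p₁(M) are the pullbacks of

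$$\kappa=K_X+\tfrac45B,\qquad p=p_1(X)-\tfrac{24}{25}\sum B_i^2.$$

If c₁(L) is the pullback of a rational class ℓ, we can check (1) on X, with κ in place of K. Condition (2) becomes q·κⁿ⁻² = 0, where

$$q=(n+1)\ell^2-2\ell\kappa+p.$$

Let a surface S be a transverse intersection of smooth divisors Y₁,…,Y_{n−2}. Put ν_j = Y_j/5 if Y_j is a component of B, and ν_j = Y_j if it is transverse to B. Define κ_S and p_S using the boundary cut on S by the remaining components of B. Adjunction gives κ_S = κ + Σν_j and p|_S = p_S + Σν_j². Hence

$$q\cdot S=3\ell^2-2\ell\kappa_S+p_S+\sum_j(\ell+\nu_j)^2.\tag{6}$$

**Lemma 1.** *We have q·S = 0 in each of the following cases.*

(a) *S is ℙ² blown up at four general points, with line class m and total exceptional class e. The boundary consists of the ten (−1)-curves, 5ℓ = 3m−e, and every 5ν_j = −m.*

(b) *S = ℙ¹×ℙ¹, with three fibres of each ruling as boundary, n = 3, 5ℓ = (1,2) and ν₁ = −ℓ.*

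(c) *S and its boundary are as in (b), n = 4, 5ℓ = (1,1), ν₁ = −ℓ and ν₂ = 0.*

*Proof.* In (a), κ_S = 3ℓ, ℓ² = 1/5 and p_S = −9 + 48/5 = 3/5. Also (2m−e)² = 0. So (6) equals 3/5 − 6/5 + 3/5 = 0.

In (b) and (c), 5κ_S = (2,2) and p_S = 0. Then 25q·S equals 12 − 12 and 6 − 8 + 2 respectively. ∎

### Cubic forms

Let C₀ ∈ H⁰(X, S³T\*⊗𝒪(2H)) for a divisor class H. Take coordinates (s,t) near a general point of B_i = {s = 0}. Say that C₀ has *type (m,k)* along B_i if

$$C_0=s^m(P_0+sP_1),$$

where P₀ and P₁ are cubic forms in ds/s and the dt_j with holomorphic coefficients, and P₀ has degree at most k in ds/s. For example, if C₀ pulls back to zero on B_i, it has type (1,1).

Substituting s = w⁵ shows that f\*C₀ vanishes along B_i′ to order at least 5m−k. Choose even integers b_i ≤ 5m_i−k_i and set

$$L=f^*\mathcal O(-H)\otimes\mathcal O\Big(\sum\tfrac{b_i}2B_i'\Big),\qquad \ell=-H+\sum\tfrac{b_i}{10}B_i.\tag{7}$$

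Dividing f\*C₀ by the equation of Σb_iB_i′ gives a holomorphic section C of S³T\*_M⊗L⁻².

If b_i < 5m_i−k_i, then C vanishes on B_i′. If equality holds, then at every point of B_i′ the cubic C is divisible by $dw_i^{k_i}$. Consequently:

**(Z)** C vanishes over every point where components with Σk_i > 3 meet.

## 5. Proof of Theorem A

In each dimension we verify all the hypotheses of Theorem C, including the existence of a zero of C.

### 5.1. Dimension two

Let J be an elliptic curve and A = {x₁+x₂+x₃ = 0} ⊂ J³. The three curves x_i = 0 meet only at the origin. Let X be the blow-up of A at the origin, with exceptional curve Z. Let D = D₁+D₂+D₃ be the sum of the strict transforms, and put B = D+Z. Then D_i² = Z² = −1, D_iZ = 1, and the D_i are disjoint.

A 5-cycle is a commutator in S₅. So there is a connected cover φ: Y → J of degree five, totally ramified over 0 and unramified elsewhere. The surface

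$$\{\varphi(y_1)+\varphi(y_2)+\varphi(y_3)=0\}\subset Y^3$$

has exactly one singular point, with local equation w₁⁵+w₂⁵+w₃⁵ = 0. Its blow-up M at that point is a quintic cover of (X,B) of degree 125. It is connected because the preimage of Z is the Fermat quintic curve.

The form C₀ = dx₁dx₂dx₃, with H = 0, is nondegenerate on A. It has type (1,1) along D and type (3,3) along Z. Take b = 4 on D and b = 10 on Z. Since 10 < 12, the form C vanishes over Z. We get

$$5\ell=2D+5Z,\qquad 5\kappa=4D+9Z,$$

$$25\ell^2=23,\qquad 25\ell\kappa=45,\qquad 25\kappa^2=87,\qquad 25p=-75+96=21.$$

The class κ is ample by Nakai's criterion: κD_i = 1, κZ = 3/5, and every other curve meets B. Condition (1) reads 45 ≤ 87 < 135. Condition (2) reads

$$3\cdot23-2\cdot45+21=0.$$

So Theorem C applies. The surface M has c₁² = 435 and c₂ = 165. Hence it is not even biholomorphic to a quotient of the ball or the bidisc.

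As J varies with the monodromy of φ fixed, these surfaces form a smooth family, so they are diffeomorphic. Each maps onto its curve J. A given surface maps onto only countably many elliptic curves, since they are quotients of its Albanese variety. Thus there are uncountably many biholomorphism classes.

### 5.2. Dimension three

Consider the twelve planes z_i = ±z_j in ℙ³, the mirrors of the Weyl group W(D₄). There are twelve six-fold points: the four coordinate points and (1:±1:±1:±1). There are sixteen triple lines. Each triple line contains three six-fold points, each six-fold point lies on four triple lines, and each plane contains four triple lines.

Blow up these points and then these lines to obtain X. Let F and Z be the sums of the exceptional divisors over the points and the lines. Let D be the strict transform of the union of the planes, and h the hyperplane class. Then B = D+Z+F has simple normal crossings, and

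$$D=12h-3Z-6F,\qquad K_X=-4h+Z+2F.$$

The maximal sets of intersecting components have the forms (D,D,D), (F,D,D) and (F,Z,D). Divide the equations of the planes through the corresponding point of ℙ³ by the equation of a plane of the arrangement missing it. The resulting order vectors include, respectively:

* the standard basis;
* (1,0,0), (1,1,0), (1,0,1);
* (1,0,0), (1,1,0), (1,1,1).

Each triple is a basis of ℤ³, so (U) holds.

**The cubic form.** Put p_{ij} = z_i dz_j − z_j dz_i and

$$C_0=p_{12}p_{23}p_{31}-p_{02}p_{23}p_{30}+p_{01}p_{13}p_{30}-p_{01}p_{12}p_{20}\in H^0(\mathbb P^3,S^3T^*(6)).$$

In the chart z₀ = 1, its value at (1:1:0:0) is dz₁(dz₂²−dz₃²), which is nondegenerate.

The form C₀ is alternating under permutations of the coordinates and invariant under sign changes. So every reflection of W(D₄) changes its sign. This determines its types, as follows. Near a given point we trivialise 𝒪(6) by a linear form invariant under the reflections fixing that point.

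* On each mirror C₀ pulls back to zero. So it has type (1,1) along D.
* Near a general point of a triple line, let x₁, x₂ be normal coordinates on which S₃ acts by its reflection representation. Grade C₀ by total degree in (x,dx). The only anti-invariant of degree at most two is x₁dx₂−x₂dx₁ = x₁²d(x₂/x₁). So C₀ has type (2,0) along Z.
* At a six-fold point grade in the same way, now with three coordinates and the group S₄. The part of degree d ≥ 3, evaluated on the Euler field, is an anti-invariant polynomial of degree d. It vanishes for d < 6. Hence the part of degree three is zero, and the part of degree four has no (ds/s)³ term. So C₀ has type (4,2) along F.

Take b = 4, 10, 18 on D, Z, F respectively, and H = 3h. By (Z), the form C vanishes over the points of kind (F,D,D). We obtain

$$5\ell=9h-Z-3F,\qquad 5\kappa=28h-3Z-10F.$$

**Ampleness and condition (1).** The class N = 3h−F is base point free. Indeed, the cubics z_i(z_j²−z_k²), with i, j, k distinct, cut out the twelve reduced points. The class P = 4h−Z−2F is also base point free. It contains the disjoint strict transforms of

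$$(z_0^2-z_1^2)(z_2^2-z_3^2)=0\quad\text{and}\quad(z_0^2-z_2^2)(z_1^2-z_3^2)=0.$$

The only curves on which both h and N vanish are the fibres of Z over the lines, and P has degree one on these. Therefore 5κ = 3P+4N+4h is ample. Condition (1) follows from

$$5(\kappa-2\ell)=P+2N,\qquad 5(4\ell-\kappa)=P+4h.$$

**Condition (2).** It suffices to show that q·F = q·Z = q·h = 0.

On a component of F, the classes h, Z, F restrict to 0, e, −m. So Lemma 1(a) applies.

The strict transform of a triple line has normal bundle 𝒪(−2)². Thus a component of Z is ℙ¹×ℙ¹, on which h, Z, F restrict to (0,1), (−1,−2), (0,3). So Lemma 1(b) applies.

A general plane becomes ℙ² blown up at sixteen points. Its boundary consists of twelve (−3)-curves and sixteen (−1)-curves. On it,

$$5\ell=9h-Z,\quad 5\kappa_S=33h-3Z,\quad \nu_1=h,\quad 25p_S=-25\cdot45+24\cdot52=123.$$

By (6),

$$25\,q\cdot h=3\cdot65-2\cdot249+123+180=0.$$

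So Theorem C applies.

### 5.3. Dimension four

Let X be Naruki's cross-ratio variety [Na]. It is a smooth projective fourfold with an action of W = W(E₆). We use the following published facts.

**(N1)** [Na; CG, §§1–4] The boundary B = D+Z has simple normal crossings. The divisor D has 36 components D_α, each fixed pointwise by a reflection of W. The divisor Z has 40 disjoint components isomorphic to (ℙ¹)³, with normal bundle 𝒪(−1,−1,−1). On each of them D cuts three fibres of each projection to ℙ¹. The canonical class is K_X = (Z−D)/4.

**(N2)** [CG, §4] The normal class of D_α is a rational combination of the boundary divisors of D_α. A non-empty intersection D_α∩D_β is ℙ² blown up at four general points, and both D_α and D_β restrict to −m on it. On this surface Z cuts the four exceptional curves, and the other components of D cut the six lines.

**(N3)** [AF; CG, §§1, 2, 4] Let U be the ten-dimensional irreducible representation of W. Coble's equivariant morphism Φ: X → ℙ(U) contracts each component of Z to a point and embeds X∖Z. Its hyperplane class is H = (D+3Z)/4. The image Φ(D_α) is a Segre cubic threefold.

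**(N4)** [CGL] Let 𝔥 be the reflection representation of W. The cone over Φ(X) is the closure of the image of an equivariant polynomial map Ψ: 𝔥 → U, homogeneous of degree nine. The coordinates of Ψ are the products of the positive roots in the subsystems of type 3A₂.

**(N5)** [HKT, §§1–2] The variety X is the log canonical compactification of X∖B, so K_X+B is ample. It is a tropical compactification with smooth structure map and strictly simplicial fan. In particular (U) holds.

The restriction of U to the index-two subgroup of W is the sum of two dual, non-isomorphic irreducible representations of dimension five [At, U₄(2)]. This subgroup therefore preserves exactly one symmetric form and one symplectic form Q, up to scale. Since U is real, W preserves the symmetric form. By Schur's lemma it cannot also preserve Q. Hence Q(wa,wb) = sgn(w)Q(a,b).

**Lemma 2.** *Coble's variety Φ(X) ⊂ ℙ⁹ is Legendrian for Q.*

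*Proof.* The 1-form β = Q(Ψ,dΨ) on 𝔥 is anti-invariant, and its coefficients have degree 17. The basic invariants f₁,…,f₆ of W have degrees at most 12. So β(grad f_i) is an anti-invariant polynomial of degree at most 28. Every anti-invariant is divisible by the product of the 36 positive roots, so β(grad f_i) = 0. These gradients span 𝔥 at a general point, hence β = 0. ∎

For a local lift σ of Φ, differentiating Q(σ,dσ) = 0 gives Q(∂_iσ,∂_jσ) = Q(σ,∂_i∂_jσ) = 0. It follows that Q(∂_iσ,∂_j∂_kσ) is symmetric in i, j, k and defines a section

$$C_0\in H^0(X,S^3T^*\otimes\mathcal O(2H)).$$

For every local holomorphic vector field v we have C₀(v,v,v) = Q(vσ,v²σ).

**Lemma 3.** *C₀ is generically nondegenerate. It has type (1,1) along D and type (2,0) along Z.*

*Proof.* The two eigenspaces of a reflection on U are Q-isotropic. So they have dimension five and are dual to each other. Call them U₊ and U₋, labelled so that Φ(D_α) ⊂ ℙ(U₊).

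Near a general point of D_α, choose coordinates in which the reflection is (s,t) ↦ (−s,t). An equivariant lift has the form

$$\sigma=\sigma_+(t)+s\,\sigma_-(t)+O(s^2),\qquad \sigma_\pm\in U_\pm.$$

Since Φ is an immersion there, σ₋ ≠ 0. By Lemma 2, Q(σ₋,·) defines the tangent hyperplane of the Segre cubic at σ₊. The reflection changes the sign of C₀. So along s = 0,

$$C_0=3\,ds\cdot\mathrm{II}+c\,ds^3,$$

where II is the second fundamental form of the Segre cubic. This gives type (1,1). The dual of the Segre cubic is a hypersurface, the Igusa quartic, so II is generically nondegenerate. Hence so is C₀.

Near a general point of Z = {s = 0}, choose a lift σ = σ₀ + s·a(t) + O(s²) with σ₀ constant. Let ξ be a constant vector field in the t-directions. The identity Q(∂_sσ,ξσ) = 0 gives Q(a,ξa) = 0, and hence Q(a,ξ²a) = 0. For v = λs∂_s+ξ with λ constant,

$$C_0(v,v,v)=s^2Q(\lambda a+\xi a,\ \lambda^2a+2\lambda\xi a+\xi^2a)+O(s^3)=s^2Q(\xi a,\xi^2a)+O(s^3).$$

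The leading term does not involve λ. This is type (2,0). ∎

Take b = 4 on D and b = 10 on Z. By (N2) there are points where four components of D meet. So C has zeros, by (Z).

Using D = 4H−3Z we find K_X = Z−H and

$$5\ell=3H-Z=K_X+B,\qquad 5\kappa=11H-3Z=3(K_X+B)+2H.$$

Thus κ is ample. Condition (1) follows from κ−3ℓ = 2H/5 and 5ℓ−κ = B/5.

By (N1)–(N3), κ² is a rational combination of the surfaces D_α∩D_β and D_α∩Z₀, where Z₀ is a component of Z. On the first kind H = m and Z = e, so Lemma 1(a) applies. On the second kind H = 0, Z = (−1,−1) and D_α = 0, so Lemma 1(c) applies. Hence q·κ² = 0, and Theorem C applies. This completes the proof of Theorem A. ∎

## 6. Proof of Theorem B

**Lemma 4.** *Let N be a complete connected Riemannian manifold. Let u: N → [−∞,∞) be continuous, and smooth where it is finite. Suppose there are ε, c > 0 such that Hess u ≥ cg wherever u is finite and |∇u| ≤ ε. If u has a critical point p, then u is finite everywhere, p is its only critical point, and*

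$$u(x)\ge u(p)+\varepsilon\,d(p,x)-\varepsilon^2/c.\tag{8}$$

*Proof.* Consider a trajectory of −∇u along which u is bounded below. Then ∫|∇u|²dt is finite. By the Cauchy–Schwarz inequality and completeness, the trajectory exists for all positive time. It must enter the set {|∇u| ≤ ε}.

On that set (d/dt)|∇u|² ≤ −2c|∇u|². So the trajectory stays there, has remaining length at most ε/c, and converges to a critical point. Every critical point is a nondegenerate local minimum, so its basin of attraction is open.

Let 𝔅 be the basin of p. On the closure of 𝔅 we have u ≥ u(p), and this closure is invariant under the flow. Each point of the closure therefore lies in the basin of some critical point. That basin is open and meets 𝔅, so it equals 𝔅. Thus 𝔅 is open and closed, and 𝔅 = N.

Finally, the part of the trajectory from x on which |∇u| > ε has length at most (u(x)−u(p))/ε. This proves (8). ∎

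We now work on M̃.

**The cubic form is bounded.** This is due to Lu [Lu]; we recall the argument. Put $P_{i\bar j}=\sum C_{ikl}\overline{C_{jkl}}$. By (5), Ric = P − (n+1)g, which is bounded below. The Bochner formula for the holomorphic section C of S³T\*⊗L⁻² gives

$$g^{i\bar j}\partial_i\partial_{\bar j}|C|^2=|\nabla C|^2+3|P|^2-(n+3)|C|^2\ge\tfrac3n|C|^4-(n+3)|C|^2.$$

The Cheng–Yau maximum principle [CY] yields |C|² ≤ n(n+3)/3.

**Central charges.** For a nonzero real vector γ ∈ V, let ζ = Q(γ,·)|_L. This is a holomorphic section of L⁻¹. Put u_γ = log|ζ|².

By (4), ∇_vζ = Q(γ,θ_v·) and ∇²_{v,v}ζ = Q(γ,θ_v²·). Since γ is real, the functional Q(γ,·) has the same norm on E₁ as on E₂. Therefore

$$|\nabla^2_{v,v}\zeta|\le|C|\,|v|^2\,|\nabla\zeta|.$$

Where ζ ≠ 0, the covariant derivatives of u = u_γ are

$$u_i=\frac{\nabla_i\zeta}{\zeta},\qquad u_{i\bar j}=g_{i\bar j},\qquad u_{ij}=\frac{\nabla_i\nabla_j\zeta}{\zeta}-u_iu_j.$$

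It follows that

$$\operatorname{Hess}u\,(v+\bar v,v+\bar v)\ge2|v|^2\big(1-|C|\,|\partial u|-|\partial u|^2\big).$$

Since C is bounded, u_γ satisfies the Hessian hypothesis of Lemma 4.

A point is critical exactly when Q(γ,·) vanishes on E₁ there, and hence also on E₂. This happens exactly when γ = Re σ for a nonzero vector σ of L at that point.

**Part 1.** Fix p ∈ M̃ and take γ = Re σ with 0 ≠ σ ∈ L_p. By Lemma 4, u_γ is a smooth exhaustion function whose only critical point is a nondegenerate minimum. So M̃ is diffeomorphic to ℝ²ⁿ. The function is strictly plurisubharmonic, so M̃ is Stein.

**Part 2.** Suppose that Re σ = Re σ′ = γ, for nonzero σ ∈ L_p and σ′ ∈ L_{p′}. Both p and p′ are critical points of u_γ. So p = p′, and then σ = σ′. Thus the local diffeomorphism Re: L∖0 → V is injective. Let 𝒟 be its image.

In particular the period map is an injective immersion. The exhaustion u_γ of Part 1 is the pullback of the function

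$$[\sigma]\mapsto\log\frac{|Q(\gamma,\sigma)|^2}{\langle\sigma,\sigma\rangle},$$

which is bounded above on compact sets of positive lines. So the period map is proper, and hence a closed embedding.

**Part 3.** The group π₁(M) acts freely and properly on L∖0, and therefore, through ρ, on the open set 𝒟. So ρ is faithful and has discrete image. A lattice in Sp(V) acts ergodically on V by Moore's theorem [Mo], so the image is not a lattice.

With p and γ as in Part 1,

$$u_\gamma(gp)=u_{\rho(g)^{-1}\gamma}(p)\le2\log\|\rho(g)\|+\text{const}.$$

Together with (8), this gives the stated inequality. ∎

If M is compact, the quotient of ℙ(𝒟) by π₁(M) is a circle bundle over M. This gives the cocompact actions stated in the introduction.

## References

* [AC] D. Alekseevsky, V. Cortés, Classification of stationary compact homogeneous special pseudo-Kähler manifolds of semisimple groups, *Proc. London Math. Soc.* 81 (2000).
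* [ACD] D. Alekseevsky, V. Cortés, C. Devchand, Special complex manifolds, *J. Geom. Phys.* 42 (2002).
* [AF] D. Allcock, E. Freitag, Cubic surfaces and Borcherds products, arXiv:math/0002066.
* [At] J. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.
* [CDS] V. Cortés, M. Dyckmanns, S. Suhr, Completeness of projective special Kähler and quaternionic Kähler manifolds, *Springer INdAM Ser.* 23 (2017).
* [Ce] S. Cecotti, Special geometry and the swampland, *JHEP* 09 (2020) 147.
* [CG] E. Colombo, B. van Geemen, The Chow group of the moduli space of marked cubic surfaces, arXiv:math/0210465.
* [CGL] E. Colombo, B. van Geemen, E. Looijenga, Del Pezzo moduli via root systems, arXiv:math/0702442.
* [CHM] V. Cortés, X. Han, T. Mohaupt, Completeness in supergravity constructions, *Comm. Math. Phys.* 311 (2012).
* [CY] S.-Y. Cheng, S.-T. Yau, Differential equations on Riemannian manifolds and their geometric applications, *Comm. Pure Appl. Math.* 28 (1975).
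* [DM] B. Deroin, J. Marché, Toledo invariants of topological quantum field theories, arXiv:2207.09952.
* [dWVP] B. de Wit, A. Van Proeyen, Special geometry, cubic polynomials and homogeneous quaternionic spaces, *Comm. Math. Phys.* 149 (1992).
* [FGK] S. Ferrara, G. Gibbons, R. Kallosh, Black holes and critical points in moduli space, *Nucl. Phys. B* 500 (1997).
* [Fi] S. Filip, Uniformization of some weight 3 variations of Hodge structure, Anosov representations, and Lyapunov exponents, arXiv:2110.07533.
* [FL] R. Friedman, R. Laza, Semialgebraic horizontal subvarieties of Calabi–Yau type, *Duke Math. J.* 162 (2013).
* [Fr] D. Freed, Special Kähler manifolds, *Comm. Math. Phys.* 203 (1999).
* [Hi] F. Hirzebruch, Arrangements of lines and algebraic surfaces, in *Arithmetic and Geometry II*, Birkhäuser, 1983.
* [HKT] P. Hacking, S. Keel, J. Tevelev, Stable pair, tropical, and log canonical compactifications of moduli spaces of del Pezzo surfaces, *Invent. Math.* 178 (2009).
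* [Lu] Z. Lu, On the Hodge metric of the universal deformation space of Calabi–Yau threefolds, *J. Geom. Anal.* 11 (2001).
* [Ma] M. Mantegazza, Construction of projective special Kähler manifolds, *Ann. Mat. Pura Appl.* (2021), arXiv:1908.01319.
* [Mo] C. Moore, Ergodicity of flows on homogeneous spaces, *Amer. J. Math.* 88 (1966).
* [Na] I. Naruki, Cross ratio variety as a moduli space of cubic surfaces, *Proc. London Math. Soc.* 45 (1982).
* [S1] C. Simpson, Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization, *J. Amer. Math. Soc.* 1 (1988).
* [S2] C. Simpson, Higgs bundles and local systems, *Publ. Math. IHÉS* 75 (1992).
* [St] A. Strominger, Special geometry, *Comm. Math. Phys.* 133 (1990).
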